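\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\dv}{d{\rm vol}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Orderability of universally tight three-manifolds]{Orderability and translated points of universally tight contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper answers the orderability question of Eliashberg and Polterovich for all closed universally tight contact three-manifolds: such a manifold is orderable if, and only if, its fundamental group is not free. In the orderable case we also prove the contact big fibre theorem and, for every contact form, the existence of translated points. Counted with their time-shifts there are at least four of them, which is the number conjectured by Sandon. We assume neither a filling nor a condition on Reeb orbits. Instead, we fill large compact pieces of the universal cover and prove an estimate for the Floer equation that is independent of the filling. The method also applies to a class of aspherical contact manifolds of arbitrary dimension.
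\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A closed cooriented contact manifold $M$ is \emph{orderable} if non-negative contact isotopies define a partial order on $\widetilde{\rm Cont}_0(M)$. By Eliashberg--Polterovich \cite{EP}, this happens exactly when there is no contractible positive loop of contactomorphisms. Which manifolds are orderable has been a central question of contact rigidity since their work. Two related questions ask for the existence of translated points \cite{San} and of non-displaceable fibres of involutive maps \cite{SUV}.

Djordjevi\'c, Uljarevi\'c and Zhang \cite{DUZ} derive all three forms of rigidity from one hypothesis, namely that $M$ has a suitable strong filling $W$ for which the unit of ${\rm SH}_*(W)$ is not eternal (see also \cite{AM,Cant-et,CCDR}). They propose this hypothesis as the dividing line between rigid and flexible behaviour. On the flexible side, the standard spheres of dimension at least three are not orderable \cite{EKP}. The same holds for the standard $S^1\times S^2$ and for subcritically fillable manifolds of dimension at least five \cite{HS}, and for an overtwisted $S^3$ \cite{Hed}.

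A criterion in terms of a filling says nothing when $M$ has no filling, and it can be hard to check when $M$ has one. In dimension three one would like an answer in terms of tightness and topology. We give such an answer for \emph{universally tight} manifolds, that is, for those whose universal cover $\tM$ is tight.

Section~\ref{sec:app} lists the applications. They rest on two theoretical results, Theorems~\ref{thm:defects} and~\ref{thm:cob}, which are stated in Section~\ref{sec:main} and proved in Sections~\ref{sec:top} and~\ref{sec:analysis}. Section~\ref{sec:proofs} deduces the rigidity statements, and Section~\ref{sec:free} constructs the positive loops that complete the classification. Throughout, $M$ is closed, connected and cooriented.

\subsection{Applications}\label{sec:app}
The first application is the classification.

\begin{theorem}\label{thm:order}
A closed universally tight contact three-manifold is orderable if, and only if, its fundamental group is not free. Thus the only non-orderable ones are the standard $S^3$ and the standard $\#_k(S^1\times S^2)$, $k\geqslant1$.
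\end{theorem}

\begin{cor}
A point of a normal complex surface is singular if, and only if, its contact link is orderable.
\end{cor}
\begin{proof}
The link is universally tight \cite{LO} and irreducible \cite{Neu}. Hence its fundamental group is free only if it is trivial, and by \cite{Mum} this happens exactly at smooth points.
\end{proof}

For the second application, fix a contact form $\alpha$ with Reeb flow $\varphi_R^t$. A point $x$ is a \emph{translated point} of $\varphi\in{\rm Cont}_0(M)$ with \emph{time-shift} $\eta$ if $\varphi(x)=\varphi_R^\eta(x)$ and $(\varphi^*\alpha)_x=\alpha_x$. Sandon \cite[Conjecture~1.2]{San} conjectured that the number of translated points is at least the minimal number of critical points of a function on $M$. For a three-manifold with non-free fundamental group this number is four, see \cite{GG}. On the standard $S^3$ there need not be any translated point \cite{Cant-no}.

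\begin{theorem}\label{thm:trans}
Let $M$ be a closed universally tight contact three-manifold whose fundamental group is not free, and let $\alpha$ be any contact form on it. Then every $\varphi\in{\rm Cont}_0(M)$ has at least four translated points, counted with their time-shifts. There are four distinct translated points unless some translated point lies on a contractible closed Reeb orbit.
\end{theorem}

Proposition~\ref{prop:shifts} adds a bound on the time-shifts. For the third application, call a smooth map $F:M\to\R^N$ \emph{contact involutive} if, for some contact form, its components are Reeb invariant and their contact Poisson brackets vanish \cite{SUV,DUZ}.

\begin{theorem}\label{thm:fibre}
Let $M$ be as in Theorem~\ref{thm:trans}. Then every contact involutive map on $M$ has a fibre that no contact isotopy displaces.
\end{theorem}

The final application concerns all dimensions. We say that $\tM$ is \emph{locally fillable} if each of its compact subsets has a neighbourhood contactomorphic to an open subset of the connected boundary of a Liouville domain. The domain may depend on the subset. For example, open subsets of the standard contact Euclidean space are locally fillable.

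\begin{theorem}\label{thm:high}
Let $M$ be a closed aspherical contact manifold of dimension $n$ such that $\tM$ is locally fillable. Then $M$ is orderable, and the conclusions of Theorems~\ref{thm:trans} and~\ref{thm:fibre} hold for $M$, with $n+1$ in place of four.
\end{theorem}

\begin{remark}
Tight contact structures with overtwisted universal cover are not treated here. We also do not know whether the exception at the end of Theorem~\ref{thm:trans} is needed.
\end{remark}

\subsection{Novelty}
We compare the results with earlier work and indicate where the ideas come from.

\medskip

(1) The closest general orderability theorems need a filling with non-trivial Floer theory \cite{AM,Cant-et,CCDR,DUZ}, an equivariant filling of a finite cover \cite{CKZ}, or a \emph{hypertight} contact form, that is, one without contractible Reeb orbits \cite{AFM}. Lens spaces are treated in \cite{GKPS,CKZ}. Theorem~\ref{thm:order} needs {\bf no filling and no special contact form}. For instance, take the connected sum of two copies of $(\R^3/2\pi\Z^3,\ker(\cos 2z\,dx-\sin 2z\,dy))$. It is universally tight \cite{Col}, it has no hypertight form \cite{Hof}, and none of its finite covers is strongly fillable \cite{Gay}.

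(2) For hypertight manifolds, existence and Morse estimates for translated points are proved in \cite{AFM,MN}, and cup-length estimates under further assumptions appear in \cite{AH}. Allais \cite{All} proved Sandon's conjecture for lens spaces with their standard contact form. Theorem~\ref{thm:trans} gives the {\bf critical point bound} with no non-degeneracy or smallness assumption. By \cite{Hof}, it contains Sandon's conjecture for every hypertight contact form in dimension three. The role of the fundamental group is similar to its role in Rudyak--Oprea's work on the Arnold conjecture \cite{RO}.

(3) The main new tool is an {\bf estimate that does not depend on the filling} (Proposition~\ref{prop:est}). It shows that a Floer sphere which reaches far into the conical end has a centre of mass on the contact boundary, well defined up to a uniformly bounded error. A contractible positive loop then bounds the filling radius \cite{Gr83} of $\tM$, much as positive scalar curvature does in Gromov--Lawson's work \cite{GL}. Building a cobordism from an inhomogeneous Cauchy--Riemann equation is Gromov's idea \cite{Gr85}, and positive loops are studied through Floer equations in the symplectization in \cite{AFM}. Our differential inequality is a version of the one behind the maximum principles of \cite{MU,DUZ}. We combine it with Moser's test functions and with an analogue of Almgren's frequency function.

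(4) Non-orderability of $\#_k(S^1\times S^2)$ is due to \cite{EKP} for $k=0$ and to Hedicke--Shelukhin \cite{HS} for $k=1$. The latter authors expected it for {\bf all $k$}. Our proof follows their reduction to the skeleton of a page, which builds on \cite{CM}. We move the skeleton by sliding a zigzag along it, an idea that appears in \cite{CFP,Nak}.

\section{Main theoretical results}\label{sec:main}

\subsection{Preliminaries}
Let $n=\dim M$. Fix a contact form $\alpha$ with Reeb vector field $R_\alpha$ and a $d\alpha$-compatible complex structure $j$ on $\xi=\ker\alpha$. They determine the metric $\alpha^2+d\alpha(\cdot,j\cdot)$. We lift these data to $\tM$ and write $Q_\rho$ for the closed $\rho$-neighbourhood of $Q\subset\tM$.

The vector field of a contact Hamiltonian $h$ is normalized by $\alpha(X_h)=h$, which is opposite to the sign in \cite{DUZ}. Its flow $\varphi^t_h$ lifts to the symplectization $(\R\times M,e^a\alpha)$ as the flow of
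\[ \hX_h=X_h-dh(R_\alpha)\,\partial_a. \]
If each $g_t$ is Reeb invariant, then $\varphi^t_g\varphi_h^t$ is generated by $(g\#h)_t=g_t+h_t\circ(\varphi^t_g)^{-1}$. A \emph{discriminant point} is a translated point with time-shift $0$, that is, the projection of a fixed point of the lift.

\subsection{Zig-zag cycles}
For $h:\R/\Z\times M\to\R$, let $\mathcal P(h)$ be the set of discriminant points $x$ of $\varphi_h^1$ for which the loop $t\mapsto\varphi_h^t(x)$ is contractible. We call $h$ \emph{admissible} if $\mathcal P(h)=\varnothing$. This is a $C^2$-open condition, and small non-zero constants satisfy it.

\begin{dfn}
A \emph{zig-zag cycle} is a sequence of smooth paths $\{h_i^s\}_{s\in[0,1]}$, $i=1,\dots,l$, of $1$-periodic contact Hamiltonians, with admissible endpoints, such that pointwise
\[ 0>h_1^0,\qquad h_i^1>h_{i+1}^0\quad(1\leqslant i<l),\qquad h_l^1>0. \]
A \emph{defect} is a pair $(i,s)$ such that $h_i^s$ is not admissible. The cycle is \emph{finite} if it has finitely many defects and every set $\mathcal P(h_i^s)$ is finite.
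\end{dfn}

The name refers to the zig-zag isomorphisms of \cite[Section~2.1]{DUZ}. Given a filling, a cycle with no discriminant points at all would produce a map ${\rm HF}_*(\varepsilon)\to{\rm HF}_*(-\varepsilon)$, against the direction of continuation. The definition itself needs no Floer homology.

\begin{theorem}\label{thm:defects}
Let $M$ be as in Theorem~\ref{thm:trans} or as in Theorem~\ref{thm:high}. Then every finite zig-zag cycle on $M$ has at least $n+1$ defects.
\end{theorem}

\subsection{Controlled cobordisms}
Let $G\subset\pi_1(M)$ be a finite subgroup, possibly trivial, acting on $\tM$ by deck transformations.

\begin{dfn}
A \emph{$G$-filling} of a compact $G$-invariant set $Q\subset\tM$ consists of a Liouville domain $(W,\lambda)$ of dimension $n+1$ with connected boundary $Y$, an action of $G$ on $W$ that preserves $\lambda$ and is free on $Y$, and an equivariant contact embedding of a neighbourhood of $Q$ into $Y$.
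\end{dfn}

We then regard $Q$ as a subset of $Y$, and extend $\alpha$ and $j$ from a neighbourhood of $Q$ to $G$-invariant data on $Y$. This gives $Y$ a Riemannian distance.

\begin{theorem}\label{thm:cob}
Suppose that a closed contact manifold $M$ has a finite zig-zag cycle with $m\geqslant0$ defects. Then every sufficiently large $\rho$ has the following property. For every $G$, every compact $G$-invariant $Q\subset\tM$ and every $G$-filling of $Q_\rho$ with boundary $Y$, there are a compact oriented manifold $X$ with a free orientation preserving $G$-action and $\partial X=Y\sqcup X_1$, and a continuous $G$-invariant function $D:X\times Y\to[0,\infty)$, such that:
\begin{enumerate}[(1)]
\item $D=\dist$ on $Y\times Y$, and for all $x\in X$ and $y,y'\in Y$,
\[ |D(x,y)-D(x,y')|\leqslant\dist(y,y')\leqslant D(x,y)+D(x,y'). \]
\item Every $x\in X$ has a \emph{centre}, meaning a point $y\in Y$ with $D(x,y)<\rho$.
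\item $X_1$ is covered by $G$-invariant open sets $U_0,\dots,U_m$. Every $x\in U_0$ has a centre outside $Q$. For $i\geqslant1$, there is a locally constant equivariant map $z_i:U_i\to Y$ such that $z_i(x)$ is a centre of $x$.
\end{enumerate}
\end{theorem}

The point is that $\rho$ depends neither on $Q$ nor on the filling. By (1), any two centres of the same point are less than $2\rho$ apart.

\section{Proofs of Theorems \ref{thm:trans}, \ref{thm:fibre} and \ref{thm:high}}\label{sec:proofs}

In this section, $M$ is as in Theorem~\ref{thm:defects}.

\begin{prop}\label{prop:order}
$M$ is orderable.
\end{prop}
\begin{proof}
Otherwise there is a smooth family $\{\phi^s_t\}_{t\in\R/\Z}$ of based loops in ${\rm Cont}_0(M)$ with $\phi^0$ constant and $\phi^1$ positive. Let $h^s$ be the Hamiltonian of $\phi_t^s\varphi_R^{-\varepsilon t}$. It is $1$-periodic, and its time-one map is $\varphi_R^{-\varepsilon}$. For small $\varepsilon>0$, every $h^s$ is admissible and $h^0=-\varepsilon<0<h^1$. This is a zig-zag cycle without defects, which contradicts Theorem~\ref{thm:defects}.
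\end{proof}

For $h:[0,1]\times M\to\R$, let $\mathcal T_h\subset M\times\R$ consist of the pairs $(x,\eta)$ such that $x$ is a translated point of $\varphi_h^1$ with time-shift $\eta$ and the loop $t\mapsto\varphi_R^{-\eta t}\varphi_h^t(x)$ is contractible. This is a closed set. Put
\[ I_h:=\left[\int_0^1\min h_t\,dt,\ \int_0^1\max h_t\,dt\right]. \]

\begin{prop}\label{prop:shifts}
The set $\mathcal T_h$ meets $M\times I_h$. If $\mathcal T_h$ is discrete, then its elements have at least $n+1$ different time-shifts in $I_h$.
\end{prop}
\begin{proof}
Reparametrizing time changes neither $\mathcal T_h$ nor $I_h$, so assume $h_t=0$ for $t$ near $0$ and $1$. Suppose that $\mathcal T_h$ is discrete or misses $M\times I_h$. In both cases, $\mathcal T_h$ has finitely many elements over $I_h$ and no further ones over a slightly larger open interval. Choose smooth $1$-periodic functions $b^0(t)>\max h_t$ and $b^1(t)<\min h_t$ whose integrals lie in this interval, and let $b^s=(1-s)b^0+sb^1$.

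The Hamiltonians $h^s=(-b^s)\#h$ are $1$-periodic and satisfy $h^0<0<h^1$. With $\eta_s=\int_0^1b^s\,dt$, we have $\mathcal P(h^s)=\{x\,|\,(x,\eta_s)\in\mathcal T_h\}$. So $\{h^s\}$ is a finite zig-zag cycle whose defects correspond to the time-shifts in $I_h$. Theorem~\ref{thm:defects} gives both claims.
\end{proof}

\begin{prop}\label{prop:fibre}
Every contact involutive map $F:M\to\R^N$ has a non-displaceable fibre.
\end{prop}
\begin{proof}
Use a contact form for which $F$ is involutive. The flows of functions of $F$ preserve $\alpha$ and $F$, and they commute. Suppose that all fibres are displaceable. By compactness, $F(M)$ is covered by open sets $V_1,\dots,V_l$ such that $F^{-1}(V_i)$ is displaced by some $\psi_i=\varphi^1_{f_i}$. We may assume that $f_i$ vanishes for $t$ near $0$ and $1$. Choose $B>\max_i\max|f_i|$ and a partition of unity $1=\sum g_i$ by functions of $F$ with ${\rm supp}\,g_i\subset F^{-1}(V_i)$.

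Let $k$ be a function of $F$ and let $c\in\R$. A fixed point $x$ of $\varphi^1_{cg_i}\varphi^1_k\psi_i$ satisfies $F(\psi_i(x))=F(x)$. It therefore lies outside $F^{-1}(V_i)$ and is fixed by the flow of $g_i$. Hence the discriminant points of $\varphi^1_{k+cg_i}\psi_i$ do not depend on $c$.

The time-shifts of a contactomorphism form a nowhere dense set \cite[Section~2.2]{DUZ}. Put $S=(3l+1)B$ and $k_0=0$. Inductively, choose $\eta_i\in(2B,3B)$ such that $\varphi^1_{k_{i-1}-\eta_i}\psi_i$ has no discriminant points, and set
\[ h_i^s=(k_{i-1}-\eta_i+sSg_i)\#f_i,\qquad k_i=k_{i-1}-\eta_i+Sg_i. \]
All $h_i^s$ are admissible. Moreover $h_1^0<0$, $h_i^1>k_i-B>h^0_{i+1}$ and $h_l^1>S-3lB-B=0$. This contradicts Theorem~\ref{thm:defects}.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:trans}, \ref{thm:fibre} and~\ref{thm:high}]
By Proposition~\ref{prop:shifts}, $\mathcal T_h$ has at least $n+1$ elements. If $(x,\eta)$ and $(x,\eta')$ are two different ones, then $x$ lies on a contractible closed Reeb orbit of period $|\eta-\eta'|$. The remaining claims are Propositions~\ref{prop:order} and~\ref{prop:fibre}.
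\end{proof}

\section{Proof of Theorem~\ref{thm:defects}}\label{sec:top}

We deduce Theorem~\ref{thm:defects} from Theorem~\ref{thm:cob}. Fix a finite zig-zag cycle with $m$ defects. Homology and cohomology have integer coefficients.

\begin{lemma}\label{lem:large}
Assume that $\tM$ is locally fillable. Let $f:M\to B$ be a map to a finite aspherical complex which is an isomorphism on $\pi_1$ and for which $\tilde f^*:H^n_c(\widetilde B)\to H^n_c(\tM)$ is non-zero. Then $m\geqslant n+1$.
\end{lemma}
\begin{proof}
Take $\rho>\diam M$ as in Theorem~\ref{thm:cob}. Let $\Gamma=\pi_1(M)$ and $p\in\tM$. Let $\mathcal R$ be the simplicial complex whose simplices are the subsets of $\Gamma p$ of diameter at most $4\rho$. Since $B$ is finite and aspherical, $\Gamma$ is torsion-free, so it acts freely and cocompactly on $\mathcal R$. Define an equivariant map $c_0:\tM\to\mathcal R$ by taking the barycentric coordinates of $c_0(y)$ proportional to $(2\rho-\dist(y,q))_+$, $q\in\Gamma p$.

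As $\widetilde B$ is contractible, there is an equivariant map $\mathcal R\to\widetilde B$, and its composition with $c_0$ is equivariantly homotopic to $\tilde f$. These maps and this homotopy are proper. Hence there are a finite subcomplex $K\subset\mathcal R$ and a class $\omega\in H^n(\mathcal R,\mathcal R\setminus K)$ with $\langle c_0^*\omega,[\tM]\rangle\neq0$.

Let the vertices of $K$ be within distance $\ell$ of $p$. Apply Theorem~\ref{thm:cob} with $G$ trivial and $Q$ the closed ball of radius $2\ell+14\rho$ about $p$. On the ball of half this radius, the distances of $Y$ and $\tM$ agree. Set
\[ X^\circ=\{x\in X\,|\,D(x,p)<\ell+5\rho\},\qquad \Delta_x=\{q\in\Gamma p\cap Q\,|\,D(x,q)<2\rho\}. \]
Let $x\in X^\circ$. The centres of $x$ are within $\ell+6\rho$ of $p$, so $x\notin U_0$. A point of $\Gamma p$ nearest to a centre belongs to $\Delta_x$. The points of $\Delta_x$ are within $\ell+7\rho$ of $p$ and within $4\rho$ of each other. Thus $\Delta_x$ is a non-empty simplex of $\mathcal R$.

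The weights $(2\rho-D(x,q))_+$ now define a continuous map $c:X^\circ\to\mathcal R$, with $c(x)$ in the simplex $\Delta_x$ and $c=c_0$ on $Y\cap X^\circ$. If this simplex meets $K$, then $x$ lies in the compact set $\{D(\cdot,p)\leqslant\ell+2\rho\}\subset X^\circ$. So $c^*\omega$ has compact support, and Stokes' theorem gives
\[ \langle c^*\omega,[X_1\cap X^\circ]\rangle=\pm\langle c_0^*\omega,[\tM]\rangle\neq0. \]
In particular $m\geqslant1$. Let $\{\chi_i\}$ be a partition of unity on $X_1\cap X^\circ$ subordinate to $U_1,\dots,U_m$. Assign to each point of $\tM$ a nearest point of $\Gamma p$, and let $q_i(x)\in\Delta_x$ be the point assigned to $z_i(x)$. Then $c'=\sum\chi_iq_i$ is a continuous map into the $(m-1)$-skeleton of $\mathcal R$. The linear homotopy from $c(x)$ to $c'(x)$ stays in the simplex $\Delta_x$, so the preimage of $K$ under it is compact. Therefore $c'^*\omega\neq0$, which forces $m-1\geqslant n$.
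\end{proof}

From now on $n=3$. We use the prime decomposition together with geometrization: every prime summand of $M$ is $S^1\times S^2$, a spherical space form, or a manifold with universal cover $\R^3$. A \emph{punctured sphere} is the complement in $S^3$ of the interiors of finitely many (possibly no) disjoint smooth closed balls.

\begin{lemma}\label{lem:cap}
Let $M$ be universally tight. Every compact subset of $\tM$ lies in the interior of a punctured sphere $P\subset\tM$. After a small isotopy of $\partial P$, any such $P$ can be completed by standard contact balls to the standard $S^3$. In particular, $\tM$ is locally fillable.
\end{lemma}
\begin{proof}
Cut $M$ along spheres into punctured irreducible manifolds. Then $\tM$ is a tree of pieces glued along spheres, and each piece is $S^3$ or $\R^3$ with a locally finite family of disjoint balls removed. Each piece is exhausted by punctured spheres. A union of punctured spheres glued along boundary components according to a finite tree is a punctured sphere. This proves the first claim.

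For the second we use convex surface theory \cite[Chapter~4]{Gei}. Perturb the boundary spheres to be convex. By tightness their dividing sets are connected. After a further isotopy in a collar they have the characteristic foliation of the round sphere in the standard $\R^3$, and we glue in round balls. The result $Y$ is diffeomorphic to $S^3$. The added balls can be shrunk towards their midpoints by a contact isotopy of $Y$. An overtwisted disc in $Y$ could be assumed to miss the midpoints, and could then be moved into $P$. So $Y$ is tight, and it is standard by Eliashberg's theorem \cite{El}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defects}]
For $M$ as in Theorem~\ref{thm:high}, apply Lemma~\ref{lem:large} with $B=M$. Let $M$ be as in Theorem~\ref{thm:trans}.

Suppose first that $\pi_1(M)$ is torsion-free. Then $M$ is a connected sum of aspherical manifolds $N_1,\dots,N_k$ and copies of $S^1\times S^2$, and $k\geqslant1$ because $\pi_1(M)$ is not free. Let $f$ collapse $M$ onto the wedge $B$ of the $N_i$ and of circles. This complex is aspherical, and $f$ is a homeomorphism over a small open ball in $N_1$. A lift of this ball supports a class in $H^3_c(\widetilde B)$ which pulls back to a generator. Lemmas~\ref{lem:large} and~\ref{lem:cap} give $m\geqslant4$.

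Suppose now that $\pi_1(M)$ has torsion. Then $M=(S^3/\Gamma_0)\#M'$ with $\Gamma_0\neq1$, where possibly $M'=S^3$. Let $G\subset\Gamma_0$ be a subgroup of prime order. The punctured first summand lifts to a $G$-invariant punctured sphere $P_0\subset\tM$ whose boundary spheres are permuted freely by $G$. Each of them separates $\tM$, so the components of $\tM\setminus P_0$ are permuted freely too.

Let $\rho$ be as in Theorem~\ref{thm:cob} and let $Q=(P_0)_{2\rho}$. Carry out the construction of Lemma~\ref{lem:cap} in one component of $\tM\setminus P_0$ from each orbit, and transport it by $G$. This embeds a neighbourhood of $Q_\rho$ equivariantly into a tight sphere $Y$, on which $G$ acts freely and permutes the components of $Y\setminus P_0$ freely. The quotient $Y/G$ is a universally tight lens space. By Giroux \cite{Gir} and Honda \cite{Hon}, every such space is contactomorphic to the quotient of the standard $S^3$ by a cyclic subgroup of ${\rm U}(2)$. Hence the four-ball is a $G$-filling of $Q_\rho$ with boundary $Y$, and Theorem~\ref{thm:cob} applies.

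Choose an equivariant function $\mathbf g:Y\to G$, not necessarily continuous, that is constant on each component of $Y\setminus P_0$. For $i\geqslant1$, the map $\mathbf g_i=\mathbf g\circ z_i:U_i\to G$ is equivariant and locally constant. If $x\in U_0$, then all centres of $x$ lie in one metric ball disjoint from $P_0$, so $\mathbf g$ takes a single value $\mathbf g_0(x)$ on them. Being a centre is an open condition, so $\mathbf g_0$ is locally constant. It is equivariant, and it agrees with $\mathbf g_1$ on $U_0\cap U_1$.

Assume $m\leqslant3$. Merging $U_0$ with $U_1$, we cover $X_1$ by at most three invariant open sets with continuous equivariant maps to $G$. An invariant partition of unity combines them into an equivariant map from $X_1$ to the join $G*G*G$. So the classifying map $X_1/G\to BG$ factors through a two-dimensional complex. The cobordism $X/G$ then shows that $[Y/G]=0$ in $H_3(BG)$. This is false, because a lens space generates $H_3(BG)\cong\Z/|G|$.
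\end{proof}

\section{Proof of Theorem~\ref{thm:order}}\label{sec:free}

By Proposition~\ref{prop:order}, it remains to treat the case where $\pi_1(M)$ is free, say of rank $k\geqslant0$. Then $M=\#_k(S^1\times S^2)$, and its tight contact structure is unique up to contactomorphism \cite{El,Col}. So $M$ is the ideal boundary of $(\Sigma\times\C,\lambda_\Sigma+|\zeta|^2d\theta)$. Here $\Sigma$ is the completion of a disc with $k$ Weinstein one-handles, $\zeta$ is the coordinate on $\C$, and $\theta=\arg\zeta$.

In each handle we use the Liouville form $-p\,dq+d(p\,v(q))$, where $v$ is non-increasing, vanishes exactly on a small interval around $0$, and equals $-q$ near the attaching region. The skeleton of $\Sigma$ is then a graph with one vertex and $k$ edges. Each edge contains an open arc which is the zero section of a copy of $(T^*\R,-p\,dq)$ in $\Sigma$, and these copies are disjoint.

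The open dense subset $\{\zeta\neq0\}$ of $M$ is $\Sigma\times\R/2\pi\Z$, with contact form $d\theta+\lambda_\Sigma$. Let $\Lambda_0$ be the skeleton of the page $\Sigma\times\{0\}$. Let $\mathsf r\in\widetilde{\rm Cont}_0(M)$ be the class of the loop $\zeta\mapsto e^{2\pi it}\zeta$. It is central. We write $\phi\succeq\psi$ if a non-negative path leads from $\psi$ to $\phi$ in $\widetilde{\rm Cont}_0(M)$. The first lemma is a version of a result of \cite{HS}.

\begin{lemma}\label{lem:small}
If $g\in\widetilde{\rm Cont}_0(M)$ is represented by an isotopy with compact support in $M\setminus\Lambda_0$, then $g\succeq\mathsf r^{-1}$.
\end{lemma}
\begin{proof}
Since $\mathsf r$ is central, we may conjugate $g$. Let $f$ be a positive function on the symplectization, homogeneous of degree $1/2$. For one choice of sign, the flow of $\pm f\,{\rm Im}\,\zeta$ moves every point $(w,\zeta)$ with real $\zeta$ by increasing $\zeta$ and keeping $w$ fixed. The induced contact flow pushes the closed page $\{\zeta\geqslant0\}\subset M$ into any given neighbourhood of $\Lambda_0$. So we may assume that $g$ has compact support in the complement $\Sigma\times(0,2\pi)$ of this page.

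Let $Z_\Sigma$ be the Liouville field of $\Sigma$. The time-$s$ flow of $-Z_\Sigma-(\theta-\pi)\partial_\theta$ multiplies $d\theta+\lambda_\Sigma$ by $e^{-s}$. Conjugating by a cut-off of this flow, we make the Hamiltonian of $g$ with respect to this form smaller than $2\pi$ in absolute value. The rotation loop preserves the form and has Hamiltonian $2\pi$. Hence $\mathsf rg\succeq{\rm id}$.
\end{proof}

Each copy of $T^*\R$ determines an open set $O\subset M$, the ideal boundary of $T^*\R\times\C$. Its part $\{\zeta\neq0\}$ is $J^1\R/2\pi\Z$, with coordinates $(q,P=p/|\zeta|^2,\theta)$ and contact form $d\theta-P\,dq$. The zero section is $\Lambda_0\cap O$. For a Legendrian $\Lambda\subset J^1\R$, numbers $c>0$ and $\ell$, and a function $f$ on $\R$, put
\[ \Lambda(c,\ell,f)=\{(q-\ell,\ cP+f'(q-\ell),\ c\theta+f(q-\ell))\,|\,(q,P,\theta)\in\Lambda\}. \]
Fix a smooth function $F$ with $F=0$ on $(-\infty,-1]$, $F=2\pi$ on $[1,\infty)$ and $F'>0$ in between. The next lemma is a form of the move that swings a strand around a one-handle \cite{Gom}.

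\begin{lemma}\label{lem:zigzag}
There is an embedded Legendrian line $\Lambda\subset J^1\R$, equal to the zero section outside a compact set, on which $|\theta|<\pi$ and $P\geqslant0$, with $P>0$ wherever $|q|<1$. Moreover, $\Lambda(1,0,-F)$ is Legendrian isotopic in $O$, with compact support, to the zero section.
\end{lemma}
\begin{proof}
The part $\{p>0\}$ of $O$ is $\R\times\C$, with coordinates $(q,Z=\zeta/\sqrt p)$ and contact form $|Z|^2d\theta-dq$. The graph $j^1F$ over $(-1,1)$ lies in this chart, where $Z=e^{iF}/\sqrt{F'}$. This plane curve is proper. It avoids $0$ and meets the negative real axis in a single point $-x_0$.

Choose a compactly supported Hamiltonian isotopy of $\C$ that preserves the real axis and takes $-2x_0$ to $0$. Its contact lift to $\R\times\C$ moves only a compact arc of $j^1F$, and the new plane curve avoids $(-\infty,0]$. The resulting Legendrian line therefore lifts to $\Lambda\subset\{|\theta|<\pi\}$, and this lift has the stated shape. Finally, apply the contactomorphism $(q,p,\zeta)\mapsto(q,p-F'(q)|\zeta|^2,e^{-iF(q)}\zeta)$ of $O$ to the isotopy. It takes $j^1F$ to the zero section and $\Lambda$ to $\Lambda(1,0,-F)$.
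\end{proof}

We say that an isotopy $\phi_t$ is \emph{positive at} $x$ if the curve $t\mapsto\phi_t(x)$ is positively transverse to $\xi$.

\begin{prop}\label{prop:skeleton}
Some contractible loop in ${\rm Cont}_0(M)$ is positive at every point of $\Lambda_0$.
\end{prop}
\begin{proof}
Choose $\alpha$ equal to $d\theta+\lambda_\Sigma$ near $\Lambda_0$ and near the graph $j^1(-F)$ in each set $O$.

We first treat the vertex $v_0$. Choose contactomorphisms $\Phi_b$, depending smoothly on a point $b$ of a Darboux ball around $v_0$, with $\Phi_{v_0}={\rm id}$ and $\Phi_b(v_0)=b$. If $b(t)$ is a positively transverse loop in the ball based at $v_0$, then $\gamma_t=\Phi_{b(t)}$ is a contractible loop that is positive near $v_0$. Conjugate it by a contactomorphism that slides the edges along themselves. In this way we arrange that $\gamma_t$ is positive on all of $\Lambda_0$ except for the arcs $\{|q|<q_0\}$ in the sets $O$, where $q_0\geqslant1$. Put $g_t=\alpha(d\gamma_t^{-1}\dot\gamma_t)$. There are $\varepsilon_0,C_0>0$ such that $g_t>-C_0$ everywhere, and $g_t>\varepsilon_0$ on a neighbourhood $U$ of the complement of these arcs in $\Lambda_0$.

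We now treat an edge. Along a path $\Lambda(c(t),\ell(t),f_t)$, the form $d\theta-P\,dq$ evaluates on the velocity to
\begin{equation}\label{eq:vel}
\dot c\,\theta+c\,\dot\ell\,P+\dot f_t(x),
\end{equation}
where $(q,P,\theta)\in\Lambda$ and $x=q-\ell$. Choose smooth compactly supported functions $b_-,b_+\geqslant0$ such that $\int b_->0$ and
\[ b_-(q)\leqslant P\leqslant b_+(q),\qquad|\theta|\leqslant b_+(q)\qquad\text{on }\Lambda. \]
Choose $\varepsilon>0$ with $2\varepsilon\int b_+<\varepsilon_0$. For large $S$ there is a function $c_0:[-S,S]\to[\varepsilon,\infty)$, equal to $\varepsilon$ near $\pm S$ and with $|c_0'|\leqslant\varepsilon$, which is so large in the middle that
\[ \bar\mu(x):=\int_{-S}^S\big(c_0(\ell)\,b_-(x+\ell)-2\varepsilon\,b_+(x+\ell)\big)\,d\ell>C_0\quad\text{for }|x|\leqslant q_0. \]
Note that $\bar\mu>-\varepsilon_0$ everywhere.

Let $(c(t),\ell(t))$, $t\in\R/\Z$, be a smooth loop in which $\ell$ first increases from $-S$ to $S$ with $c=c_0(\ell)$, and then returns with $c=\varepsilon$, resting at both turning points. The sum of the first two terms of \eqref{eq:vel} is at least
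\[ \mu_t(x):=\begin{cases}\dot\ell\,\big(c_0(\ell)\,b_-(x+\ell)-\varepsilon\,b_+(x+\ell)\big)&\text{on the way out,}\\ \dot\ell\,\varepsilon\,b_+(x+\ell)&\text{on the way back.}\end{cases} \]
Since $\int_0^1\mu_t\,dt=\bar\mu$, the compactly supported functions $f_t=\int_0^t(\bar\mu-\mu_{t'})\,dt'$ form a smooth loop. With this choice, \eqref{eq:vel} is at least $\bar\mu(x)$. The same bound holds for the loop
\[ \Lambda\big(c(Nt)/N,\ \ell(Nt),\ -F+f_{Nt}/N\big),\qquad N\in\mathbb N. \]
For large $N$, this loop stays close to $j^1(-F)$, and its part over $|x|\geqslant q_0$ lies in $U$.

The Legendrians $\Lambda(c,\ell,-F+f)$ with $0<c\leqslant1$ and $f$ compactly supported are embedded in $O$, because $|c\theta|<\pi$ on $\Lambda$. Their parameters form a convex set. By Lemma~\ref{lem:zigzag}, our loop is therefore freely homotopic, with compact support in $O$, to the constant loop at the zero section. We do this on all edges. Legendrian isotopy extension with parameters gives a contractible free loop $\psi_t$ in ${\rm Cont}_0(M)$, supported in the sets $O$, such that $\psi_t(\Lambda_0)$ runs through the loops just constructed. For $x\in\Lambda_0$ we have $g_t(\psi_t(x))+\alpha(\dot\psi_t(x))>0$. This says that $\psi_0^{-1}\gamma_t\psi_t$ is positive at $x$.
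\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $\phi_t$ be the loop of Proposition~\ref{prop:skeleton} and let $T>0$. For large $N$, the path $\psi_t=\varphi_R^{-Tt}\phi_{Nt}$ is positive on $\Lambda_0$, and it represents the class $\tilde\varphi_R^{-T}$ of the Reeb path. Choose an everywhere positive Hamiltonian that agrees with that of $\psi_t$ near $\{(t,\psi_t(x))\,|\,x\in\Lambda_0\}$, and let $p_t$ be its flow. Then $p_t^{-1}\psi_t$ is supported in $M\setminus\Lambda_0$. Lemma~\ref{lem:small} gives
\[ \tilde\varphi_R^{-T}\succeq[\{p_t^{-1}\psi_t\}]\succeq\mathsf r^{-1}\succeq\tilde\varphi_R^{-C}, \]
where $C$ is the maximum of the Hamiltonian of the rotation loop. Taking $T=C+\varepsilon$, we obtain ${\rm id}\succeq\tilde\varphi_R^{\varepsilon}\succeq{\rm id}$. Since $\varphi_R^\varepsilon\neq{\rm id}$ for small $\varepsilon>0$, the relation is not a partial order.
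\end{proof}

\section{Floer spheres in local fillings}\label{sec:analysis}

This section proves Theorem~\ref{thm:cob}. The manifold $X$ will be a moduli space of solutions of a Floer equation on the sphere. Section~\ref{sec:data} sets up the equation, Section~\ref{sec:est} produces the centres, Section~\ref{sec:quiet} relates solutions to defects, and Section~\ref{sec:moduli} constructs $X$.

\subsection{Floer data}\label{sec:data}
We first make all choices that depend only on $M$ and on the cycle. For a small $\varepsilon>0$, join the paths of the cycle by the straight segments
\[ 0\to-\varepsilon\to h_1^0,\qquad h_i^1\to h_{i+1}^0,\qquad h_l^1\to\varepsilon\to0. \]
These segments are strictly decreasing, and all corners are admissible. Parametrize the resulting path so that it stops to infinite order at the corners and nowhere else. We obtain a smooth family $k^\tau$, $\tau\in[0,1]$, with $k^\tau=-\tau$ near $\tau=0$ and $k^\tau=1-\tau$ near $\tau=1$. There are a compact set $T\subset(0,1)$ and $\delta_0>0$ such that
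\begin{equation}\label{eq:desc}
\partial_\tau k^\tau\leqslant-\delta_0\quad\text{for }\tau\notin T,
\end{equation}
and such that $k^\tau$ is admissible for all $\tau\in T$ except for $m$ interior points $\tau_1,\dots,\tau_m$.

On symplectizations, $|\cdot|$ denotes the product metric. Choose $A\geqslant1$ such that $|\partial_\tau h|\leqslant A$ and $|\hX_h|\leqslant A$ for every Hamiltonian $h=\chi k^\tau$ on $\tM$ with $0\leqslant\chi\leqslant1$ and $|d\chi|\leqslant1$.

Let $\mathcal O_i$ be the set of lifts to $\tM$ of the orbits through $\mathcal P(k^{\tau_i})$. Since the cycle is finite, there is $\varepsilon_0\in(0,\frac12]$ such that $\dist(\gamma(t),\gamma'(t))\geqslant4\varepsilon_0$ for all $t$ and all distinct $\gamma,\gamma'\in\mathcal O_i$. A loop $y$ \emph{follows} $\gamma$ if $\dist(y(t),\gamma(t))\leqslant\varepsilon_0$ for all $t$.

\begin{lemma}\label{lem:loops}
For every $\kappa>0$ there is $\delta(\kappa)\in(0,e^{-A}]$ with the following property. Let $\tau\in T$, and let $x=(a,y)$ be a loop in $\R\times\tM$ with
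\[ \int_0^1|\dot x-\hX_{k^\tau_t}(x)|^2dt\leqslant4e^A\delta(\kappa)^2. \]
Then, for some $i$, we have $|\tau-\tau_i|\leqslant\kappa$ and $y$ follows an element of $\mathcal O_i$.
\end{lemma}
\begin{proof}
Consider a sequence of such loops for which the integral tends to $0$. Project them to $\R\times M$ and translate so that $a(0)=0$. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a contractible $1$-periodic orbit of $\hX_{k^\tau}$, where $\tau\in T$ is the limit of the parameters. Hence $\tau=\tau_i$ for some $i$, and the conclusion holds far along the subsequence.
\end{proof}

Choose $\kappa_1>0$ such that the intervals $[\tau_i-\kappa_1,\tau_i+\kappa_1]$ are disjoint and contained in $T$. Put
\begin{equation}\label{eq:const}
\begin{gathered}
\delta_1=\delta(\kappa_1),\qquad\kappa=\min\Big\{\kappa_1,\frac{\varepsilon_0\delta_1}{50A}\Big\},\\
\delta=\min\{\kappa,\delta(\kappa)\},\qquad\nu=\frac{\delta_0}{4(A+\delta_0)}.
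\end{gathered}
\end{equation}
Regard $S^2$ as the compactification of the cylinder $\R\times\R/\Z$ with coordinates $(s,t)$. Choose a diffeomorphism $\tau:\R\to(0,1)$ with
\begin{equation}\label{eq:slow}
0<\tau'\leqslant\nu\delta^2/A,
\end{equation}
equal to $e^{4\pi s}$ for $s\ll0$ and to $1-e^{-4\pi s}$ for $s\gg0$. The metric $\tau'(s)(ds^2+dt^2)$ is smooth on $S^2$, and its area form $\dv=d\tau\wedge dt$ has total area $1$. The form $k_t^{\tau(s)}dt$ extends smoothly over the poles.

\emph{From now on, $C$, $C_1$ and $K$ denote constants that depend only on the choices made so far.} The value of $C$ may change from line to line.

Now let $\rho\geqslant2A+10$, and let $G,Q,W,Y$ be as in Theorem~\ref{thm:cob}. Choose a smooth $G$-invariant function $\chi:\tM\to[0,1]$ with $|d\chi|\leqslant1$, equal to $1$ near $Q_{2A+6}$ and supported in $Q_{2A+9}$. Extend $h^\tau=\chi k^\tau$ by zero to $Y$.

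The completion $(\hW,\lambda)$ contains the symplectization $(\R\times Y,e^a\alpha)$. Let $r:\hW\to[0,\infty)$ be a smooth non-decreasing function of $a$, equal to $e^a$ for $a\geqslant0$ and to $0$ outside $\{a>-1\}$. Put $H^\tau=rh^\tau$, and define $X_H$ by $d\lambda(\cdot,X_H)=dH$. On $\{a\geqslant0\}$ we have $X_H=\hX_h$. Let $J$ be a $G$-invariant compatible almost complex structure on $\hW$ with $J\partial_a=R_\alpha$ and $J|_\xi=j$ on $\{a\geqslant-1\}$. There, $|\cdot|_J^2=e^a|\cdot|^2$.

For a number $L$, consider the pairs $(\sigma,u)$ with $\sigma\in[0,1]$ and $u:S^2\to\hW$ that satisfy
\begin{equation}\label{eq:floer}
\partial_su+J\big(\partial_tu-\sigma X_{H_t^{\tau(s)}}(u)\big)=0,\qquad\int_{S^2}r(u)\,\dv=e^L.
\end{equation}
\emph{The number $L$ is chosen last, and is large depending on everything else, including $W$.} Stokes' theorem gives the energy identity
\begin{equation}\label{eq:energy}
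\int|\partial_su|_J^2\,ds\,dt=\sigma\int_{S^2}(\partial_\tau H)(u)\,\dv\leqslant Ae^L.
\end{equation}
Write $u=(a,y)$ where $u$ lies in the symplectization. We have probability measures
\[ \mathbb P_u=e^{-L}r(u)\,\dv\ \text{ on }S^2,\qquad\mu_u=y_*\mathbb P_u\ \text{ on }Y. \]
Finally, put $N(s)=\int_0^1r(u(s,t))\,dt$.

\subsection{Estimates independent of the filling}\label{sec:est}

\begin{prop}\label{prop:est}
For large $L$, every solution of \eqref{eq:floer} satisfies:
\begin{enumerate}[(1)]
\item $r(u)\leqslant e^{L+C_1}$ everywhere;
\item $N(s)\geqslant e^{L-C}$ whenever $\tau(s)\in T$;
\item $\iint\dist(y,y')\,d\mu_u(y)\,d\mu_u(y')\leqslant C$.
\end{enumerate}
\end{prop}
\begin{proof}
We absorb $\sigma$ into $h$ and work on $\Omega=u^{-1}\{a>0\}$. Set
\[ \beta=y^*\alpha-h(y)\,dt,\qquad\vartheta=dh(R_\alpha)(y)\,dt,\qquad\mathsf e\,\dv=|\pi_\xi\partial_sy|^2ds\wedge dt, \]
where $\pi_\xi$ is the projection to $\xi$ along $R_\alpha$. The quantities $|\vartheta|$, $|\partial_\tau h|$ and $|\hX_h\otimes dt|$ are bounded by a constant $K$, also near the poles. The $\partial_a$- and $R_\alpha$-components of \eqref{eq:floer} read
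\[ \partial_sa=\alpha(\partial_ty)-h,\qquad\partial_ta+dh(R_\alpha)=-\alpha(\partial_sy). \]
In terms of the Hodge star, $\beta=*(da+\vartheta)$. The local form of the energy identity is
\[ d(e^a\beta)=e^a\big(|da+\vartheta|^2+\mathsf e-\partial_\tau h\big)\dv. \]
Since $da\wedge\beta=\langle da,da+\vartheta\rangle\dv$, it follows that
\[ d\beta=\big(\mathsf e+\langle\vartheta,da+\vartheta\rangle-\partial_\tau h\big)\dv. \]
Let $\phi$ be a smooth function with $\phi(0)=0$ and $\phi'>0$ on the range of $a|_{\bar\Omega}$. Extended by zero, $\phi(a)\beta$ is a Lipschitz form on $S^2$. From $\int d(\phi(a)\beta)=0$ we get
\[ \int_\Omega\phi'|da|^2+\phi\,\mathsf e\leqslant K\int_\Omega(\phi+\phi')|da|+\phi, \]
provided that $\phi(a)\geqslant0$. By Young's inequality,
\begin{equation}\label{eq:test}
\int_\Omega\frac12\phi'|da|^2+\phi\,\mathsf e\leqslant\int_\Omega\frac{K^2(\phi+\phi')^2}{2\phi'}+K\phi.
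\end{equation}
Let $a_+$ be equal to $a$ on $\Omega$ and to $0$ elsewhere.

For (1), take $\phi=e^{pa}-1$ with $p\geqslant1$, and put $f=e^{a_+}$. Then \eqref{eq:test} gives $\int|d(f^{p/2})|^2\leqslant Cp^2\int f^p$. The Sobolev embedding $W^{1,2}(S^2)\subset L^4(S^2)$ yields $\|f\|_{2p}\leqslant(Cp^2)^{1/p}\|f\|_p$. Iterating over $p=1,2,4,\dots$, we obtain $\max f\leqslant C\int f\leqslant C(e^L+1)$.

For (2), put $v_0=1+C_1+L$ and $v=v_0-a_+\geqslant1$. Take $\phi=1/v-1/v_0$. Then $\phi'=v^{-2}$ and $(\phi+\phi')^2/\phi'\leqslant4$, so
\begin{equation}\label{eq:log}
\int_{S^2}|d\log v|^2+\int_\Omega\frac{a}{v_0}\cdot\frac{\mathsf e}{v}\leqslant C.
\end{equation}
By (1) and the normalization in \eqref{eq:floer}, the set $\{r(u)\geqslant e^L/2\}$ has area at least $e^{-C_1}/2$. On this set $v\leqslant C$. The Poincar\'e inequality now gives $\|\log v\|_{W^{1,2}}\leqslant C$. By the trace theorem, $\int_0^1\log v(s,t)\,dt\leqslant C$ for $\tau(s)\in T$. So $v\leqslant C$ on half of each such circle, which proves (2).

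For (3), recall Trudinger's inequality \cite[Chapter~7]{GT}: on a closed surface, a bound on $\|g\|_{W^{1,2}}$ implies a bound on $\int e^{2g}$. Thus $\int v^2\leqslant C$. On $\Omega'=\{a\geqslant L/2\}$ we have $a/v_0\geqslant1/4$ and $|du|^2\leqslant C(1+|da|^2+\mathsf e)$. So \eqref{eq:log} gives $\int_{\Omega'}|du|^2v^{-2}\leqslant C$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:L1}
\int_{\Omega'}|du|\,\dv\leqslant C.
\end{equation}
Assume $L\geqslant4\diam Y$. Let $z,z'$ be points with $a\geqslant3L/4$, and let $[z,z']$ be a shortest arc between them for a round metric on $S^2$. Then
\[ \dist(y(z),y(z'))\leqslant\int_{[z,z']\cap\Omega'}|du|. \]
This is clear if the arc stays in $\Omega'$. Otherwise $a$ changes by $L/4$ along a part of the arc inside $\Omega'$, and the right-hand side is at least $\diam Y$.

The average of the round length measures of the arcs $[z,z']$, over all pairs, is rotation invariant. It is therefore a multiple of the round area. Our metric is comparable to the round one, and $\mathbb P_u\leqslant e^{C_1}\dv$. By \eqref{eq:L1}, the pairs just considered contribute at most $C$ to the integral in (3). The other pairs contribute at most $2e^{-L/4}\diam Y\leqslant2$.
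\end{proof}

\subsection{Quiet circles}\label{sec:quiet}
Let $u$ solve \eqref{eq:floer} with $\sigma=1$. Where $N(s)>0$, put
\[ E(s)=\frac1{N(s)}\int_0^1|\partial_su|_J^2\,dt. \]
For $\delta'\leqslant e^{-A}$, call the circle $\{s\}\times\R/\Z$ \emph{$\delta'$-quiet} if $N(s)\geqslant e^{L/2}$ and $E(s)\leqslant\delta'^2$. We say that it meets a subset of $Y$, or follows an orbit, if $y(s,\cdot)$ does.

\begin{lemma}\label{lem:quiet}
For large $L$, a $\delta'$-quiet circle lies in $\{a>0\}$ and satisfies
\[ \int_0^1|\partial_tu-\hX_h|^2dt\leqslant4e^A\delta'^2. \]
The loop $y(s,\cdot)$ has length at most $A+2$. In particular, if it meets $Q_{A+4}$, then it lies in the part of $\tM$ near which $h=k$.
\end{lemma}
\begin{proof}
Start at a point of the circle where $w=e^{a/2}\geqslant\sqrt N$. As long as $a>0$, we have $2\partial_tw\geqslant-Aw-|\partial_tu-X_H|_J$. The last term equals $|\partial_su|_J$, whose integral is at most $\delta'\sqrt N$. By Gronwall's inequality,
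\[ w\geqslant\big(e^{-A/2}-\delta'/2\big)\sqrt N\geqslant\tfrac12e^{-A/2}\sqrt N>1 \]
along the whole circle. Since $|\cdot|_J=w|\cdot|$, the integral bound follows. The length bound follows from it and from $|\hX_h|\leqslant A$.
\end{proof}

So Lemma~\ref{lem:loops} applies to quiet circles near $Q$. The next lemma says that one solution sees at most one orbit at each defect.

\begin{lemma}\label{lem:cross}
For large $L$, let $s_1<s_2$ be $\delta$-quiet circles that meet $Q$, with $\tau(s_1)$ and $\tau(s_2)$ in $[\tau_i-\kappa,\tau_i+\kappa]$. Then they follow the same element of $\mathcal O_i$.
\end{lemma}
\begin{proof}
We work on $I=[s_1,s_2]$, whose length is at most $C$. We write $o(1)$ for quantities that tend to $0$ as $L\to\infty$, uniformly in $u$ and $s$, with $W$ fixed. By Proposition~\ref{prop:est}(2) and \eqref{eq:energy},
\begin{equation}\label{eq:NE}
N\geqslant e^{L-C}\ \text{ on }I,\qquad\int_I(1+E)\,ds\leqslant C.
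\end{equation}
Define the action and the frequency by
\[ \mathcal A(s)=\int_0^1\big(\lambda(\partial_tu)-H(u)\big)\,dt,\qquad c(s)=\frac{\mathcal A(s)}{N(s)}. \]
Where $a\geqslant0$, the integrand equals $\lambda(J\partial_su)=dr(\partial_su)$, and its absolute value is at most $\sqrt r\,|\partial_su|_J$. On the relatively compact remainder of $\hW$, both the integrand and $dr(\partial_su)$ are bounded by $1+|\partial_su|_J$ times a constant depending on $W$. Since $N\to\infty$, we obtain
\[ |c|\leqslant\sqrt E+o(1)(1+\sqrt E),\qquad|c-N'/N|\leqslant o(1)(1+\sqrt E). \]
The energy identity gives $\mathcal A'\geqslant NE-A\tau'N$. As $c'=\mathcal A'/N-cN'/N$, it follows that
\[ c'\geqslant(E-c^2)_+-A\tau'-o(1)(1+E). \]
At the ends of $I$ we have $|c|\leqslant\kappa+o(1)$, and $\int_I\tau'\,ds\leqslant2\kappa$. Integrating over $[s_1,s]$, $[s,s_2]$ and $I$, and using \eqref{eq:NE}, we find for large $L$
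\[ |c|\leqslant4A\kappa\ \text{ on }I,\qquad\int_I(E-c^2)_+\,ds\leqslant5A\kappa. \]
Let $I'=\{s\in I\,|\,E(s)>\delta_1^2\}$. By \eqref{eq:const}, $c^2\leqslant E/2$ on $I'$. Hence
\begin{equation}\label{eq:short}
\int_{I'}\sqrt E\,ds\leqslant\frac{2}{\delta_1}\int_{I'}(E-c^2)\,ds\leqslant\frac{10A\kappa}{\delta_1}\leqslant\frac{\varepsilon_0}5.
\end{equation}

By Lemmas~\ref{lem:loops} and~\ref{lem:quiet}, the circle $s_1$ follows some $\gamma\in\mathcal O_i$, and $\gamma$ lies in $Q_{A+3}$. Put $f_t=\min\{1,(2-\dist(\cdot,\gamma(t))/\varepsilon_0)_+\}$ and
\[ \Phi(s)=\frac1{N(s)}\int_0^1r(u)\,f_t(y)\,dt. \]
This function is Lipschitz, $\Phi(s_1)=1$, and almost everywhere
\begin{align*}
|\Phi'|&\leqslant\frac1N\int_0^1\Big(|dr(\partial_su)|+\frac{r\,|\partial_sy|}{\varepsilon_0}\Big)dt\\
&\leqslant\Big(1+\frac1{\varepsilon_0}+o(1)\Big)\sqrt E\leqslant\frac2{\varepsilon_0}\sqrt E.
\end{align*}
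A circle $s\in I\setminus I'$ is $\delta_1$-quiet. If $\Phi(s)>0$, it comes within $2\varepsilon_0$ of $\gamma(t)$ at some time $t$, so it meets $Q_{A+4}$. By Lemma~\ref{lem:loops} and the choice of $\kappa_1$, it follows an element of $\mathcal O_i$. By the choice of $\varepsilon_0$, this element is $\gamma$, and $\Phi(s)=1$.

Thus $\Phi\in\{0,1\}$ outside $I'$. By \eqref{eq:short}, the variation of $\Phi$ on $I'$ is at most $2/5$, so $\Phi$ cannot pass from $1$ to $0$. Since $s_2\notin I'$, the circle $s_2$ follows $\gamma$.
\end{proof}

\subsection{The moduli space}\label{sec:moduli}

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
Let $C$ be the constant of Proposition~\ref{prop:est}(3), and let
\[ \rho\geqslant(m+1)C/\nu+2A+10. \]
This bound does not involve $G$, $Q$ or $W$. Given these, fix a large $L$.

Let $\mathcal B$ be the space of null-homotopic maps $u\in W^{3,2}(S^2,\hW)$ with $\int r(u)\,\dv=e^L$. Every such map visits $\{a\geqslant L\}$. So $\mathcal B$ is a cooriented hypersurface in a Hilbert manifold, and $G$ acts freely on it. For $x=(\sigma,u)\in[0,1]\times\mathcal B$, define
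\[ D(x,y)=\int_Y\dist(y,y')\,d\mu_u(y'). \]
This function is continuous and invariant, and it satisfies the inequalities in (1).

Let $\mathcal Z\subset[0,1]\times\mathcal B$ be the set of solutions of \eqref{eq:floer}, and let $\mathcal Z_\sigma$ be its part over $\sigma$. The solutions stay in a compact subset of $\hW$ by Proposition~\ref{prop:est}(1), and their energy is bounded by \eqref{eq:energy}. There is no bubbling, because $\hW$ is exact. Hence $\mathcal Z$ is compact in the $C^\infty$ topology \cite[Chapters~4 and~8]{MS}. By exactness again, $\mathcal Z_0$ consists of the constant maps to $\{L\}\times Y$. So $\mathcal Z_0=Y$, and $D=\dist$ there.

For $x=(\sigma,u)\in\mathcal Z$, Proposition~\ref{prop:est}(3) says that $\int D(x,y)\,d\mu_u(y)\leqslant C$. In particular, $x$ has a centre. More generally,
\begin{equation}\label{eq:markov}
\text{if }\mu_u(S)\geqslant\nu'>0,\text{ then }D(x,y)\leqslant C/\nu'\text{ for some }y\in S.
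\end{equation}

We next cover $\mathcal Z_1$. Let $\mathcal U_0\subset\{1\}\times\mathcal B$ be the open set of points that have a centre outside $Q$. For $\gamma\in\mathcal O_i$, let $\mathcal Z_{i,\gamma}$ consist of those $x\in\mathcal Z_1$ for which $D(x,\gamma(0))\leqslant\rho-1$ and some $\delta$-quiet circle with $|\tau(s)-\tau_i|\leqslant\kappa$ meets $Q$ and follows $\gamma$. These sets are compact, and only finitely many are non-empty. For fixed $i$ they are pairwise disjoint, by Lemma~\ref{lem:cross} and the choice of $\varepsilon_0$. We claim that, together with $\mathcal U_0$, they cover $\mathcal Z_1$.

Let $x=(1,u)\in\mathcal Z_1$. By \eqref{eq:energy}, $\int\partial_\tau h\,d\mathbb P_u\geqslant0$. The integrand is at most $A$, and by \eqref{eq:desc} it is at most $-\delta_0$ where $\tau\notin T$ and $y\in Q$. Therefore
\[ \mathbb P_u\big(\{\tau\in T\}\cup\{y\notin Q\}\big)\geqslant\frac{\delta_0}{A+\delta_0}=4\nu. \]
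The circles with $N<e^{L/2}$ have total mass at most $e^{-L/2}\leqslant\nu$. By \eqref{eq:slow} and \eqref{eq:energy}, those with $E>\delta^2$ have mass at most
\[ e^{-L}\delta^{-2}\int NE\,\tau'\,ds\leqslant\nu. \]
If $\mu_u(Y\setminus Q)\geqslant\nu$, then $x\in\mathcal U_0$ by \eqref{eq:markov}. Otherwise, the $\delta$-quiet circles that meet $Q$ and have $\tau\in T$ carry mass at least $\nu$. By Lemmas~\ref{lem:loops} and~\ref{lem:quiet}, we then have $m\geqslant1$, and for some $i$ those with $|\tau-\tau_i|\leqslant\kappa$ carry mass at least $\nu/m$. By Lemma~\ref{lem:cross}, they all follow one orbit $\gamma\in\mathcal O_i$, whose length is at most $A$. Now \eqref{eq:markov} gives $D(x,\gamma(0))\leqslant mC/\nu+A+1$, so $x\in\mathcal Z_{i,\gamma}$. This proves the claim.

For each $i\geqslant1$, choose equivariantly pairwise disjoint open neighbourhoods of the sets $\mathcal Z_{i,\gamma}$ in $\{1\}\times\mathcal B$, on which $D(\cdot,\gamma(0))<\rho$. Let $\mathcal U_i$ be their union, and put $z_i=\gamma(0)$ on the neighbourhood of $\mathcal Z_{i,\gamma}$. There is an invariant open neighbourhood $\mathcal N$ of $\mathcal Z$ in $[0,1]\times\mathcal B$ such that all its points have centres and its part over $\sigma=1$ lies in $\mathcal U_0\cup\dots\cup\mathcal U_m$.

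It remains to replace $\mathcal Z$ by a manifold inside $\mathcal N$. The quotient $\mathcal Z/G$ is the compact zero set of a smooth Fredholm section over the Hilbert manifold $[0,1]\times\mathcal B/G$. The Cauchy--Riemann operator of a null-homotopic sphere has index $n+1$. The parameter $\sigma$ adds one and the constraint subtracts one, so the section has index $n+1$. Determinant lines of real Cauchy--Riemann operators on $S^2$ have a canonical orientation \cite[Section~3.2]{MS}, which $G$ preserves because it preserves $J$. Over $\sigma=0$ the section is already transverse to zero: at a constant map the operator $\bar\partial$ is onto, and the constraint is non-degenerate on its kernel.

By compactness, finitely many smooth sections, supported in $\mathcal N/G$ and away from $\sigma=0$, span the cokernels along $\mathcal Z/G$. We choose them so that the same holds for the restriction to $\sigma=1$. Add a small generic linear combination of them. By Sard's theorem and the local properness of Fredholm maps, the zeros of the perturbed section near $\mathcal Z/G$ form a compact oriented $(n+1)$-manifold, with boundary over $\sigma\in\{0,1\}$. Let $X\subset\mathcal N$ be its preimage. Then $\partial X=Y\sqcup X_1$, and (1)--(3) hold with $U_i=\mathcal U_i\cap X_1$.
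\end{proof}

\end{document}
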